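\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\ga{\alpha}
\newcommand\gb{\beta}
\newcommand\gam{\gamma}
\newcommand\gd{\delta}
\newcommand\gs{\sigma}
\newcommand\gth{\theta}
\newcommand\bbZ{\mathbb Z}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Cov{\operatorname{Cov}}

\begin{document}

\title[Correlation inequalities for staircase tableaux]
{Correlation inequalities for random staircase tableaux and the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal of a weighted random staircase tableau has the law of the steady state of the asymmetric exclusion process with open boundaries. We determine the sign of the dependence in this law, for every size and all values of the five parameters. If the current flows from the denser reservoir to the thinner one, the law is negatively associated and has the stochastic covering property, in every external field. If it flows the other way, the law satisfies the FKG lattice condition.

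The same method shows that the asymmetric exclusion process on $\bbZ$, started from the step configuration, is negatively associated at all times and that its current has a log-concave distribution. One consequence is a local Tracy--Widom limit theorem.

The proofs use random height functions on planar graphs and the zeros of a multivariate $q$-analogue of the generalized Eulerian polynomials.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

Staircase tableaux were invented by Corteel and Williams \cite{CW} to describe the \emph{asymmetric exclusion process} (ASEP) with open boundaries. Each of the sites $1,\dots,n$ holds at most one particle. A particle jumps to a vacant neighbouring site at rate $1$ to the right and at rate $q$ to the left. Particles enter and leave at site $1$ at rates $\ga$ and $\gam$, and at site $n$ at rates $\gd$ and $\gb$. We assume $\ga,\gb>0$ and $\gam,\gd,q\ge0$, and denote the stationary law on $\{0,1\}^n$ by $\pi_n$. Choose a staircase tableau of size $n$ with probability proportional to its weight, and put $\tau_i=1$ if the $i$th diagonal box contains $\ga$ or $\gd$, and $\tau_i=0$ otherwise. By \cite{CW}, the vector $\tau$ has the law $\pi_n$. We will need nothing else about the tableaux.

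Hitczenko and Janson \cite{HJ} studied random staircase tableaux with $q=1$; see also \cite{Lohss}. They showed that the number of $\ga$'s on the diagonal has a generating polynomial with real roots, deduced log-concavity and a local limit theorem, and found that the diagonal boxes are negatively correlated. These facts have a common explanation. For $q=1$ the law $\pi_n$ is \emph{strongly Rayleigh} \cite{BLV}, a property preserved by symmetric exclusion according to Borcea, Br\"and\'en and Liggett \cite{BBL}.

No such theory has been available for $q\ne1$. The steady state has exact formulas for its correlations \cite{DE,UW} and precise limit theorems \cite{DEL,BW,SY}, and some of the limits are not Gaussian, which rules out the strong Rayleigh property. Moreover, the asymmetric dynamics do not preserve negative correlations. The question whether negative dependence nevertheless holds in natural cases, notably for the process on $\bbZ$ started from $\cdots111000\cdots$, goes back to Liggett \cite{Lig}; see also \cite{BBL}. The purpose of this paper is to answer it both for the steady state and for the step configuration.

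We begin with some terminology. A \emph{tilt} of a law $\mu$ on $\{0,1\}^n$ is a law proportional to $\mu(\tau)\prod_i t_i^{\tau_i}$, where the \emph{fields} $t_i$ are positive. The law is \emph{negatively associated} if $\Cov(f,g)\le0$ for all increasing $f,g$ that depend on disjoint sets of coordinates. It is \emph{positively associated} if $\Cov(f,g)\ge0$ for all increasing $f,g$.

The law has the \emph{stochastic covering property} \cite{PP} if the following holds. Let $x,x'$ be two assignments of positive probability to a set of coordinates, where $x'$ arises from $x$ by changing one $0$ to $1$. Then the conditional laws of the other coordinates given $x$ and given $x'$ can be coupled so that the second configuration arises from the first by changing at most one $1$ to $0$.

\begin{definition}
A law on $\{0,1\}^n$ is \emph{repulsive} if each of its tilts is negatively associated and has the stochastic covering property.
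\end{definition}

This class is closed under tilts, marginals, limits and the map $\tau\mapsto1-\tau$. A function $w\ge0$ on $\{0,1\}^n$ or $\bbZ^n$ satisfies the \emph{lattice condition} if
\begin{equation}\label{lattice}
w(x\wedge y)\,w(x\vee y)\ge w(x)\,w(y)\qquad\text{for all }x,y.
\end{equation}
An integer random variable $N$ is \emph{log-concave} if
\[
\P(N=k)\P(N=l)\le\P(N=k+1)\P(N=l-1),\qquad k<l.
\]

Define
\begin{align}
\Delta&:=(\ga\gb-\gam\gd)(\ga+\gb+\gam+\gd)-(1-q)(\ga+\gd)(\gb+\gam),\\
\Gamma_n&:=\ga\gb-\gam\gd q^{n-1}.
\end{align}
The stationary current has the sign of $\Gamma_n$ \cite{CW}. If the four boundary rates are positive, the \emph{reservoir densities} $\rho_L,\rho_R$ are the unique solutions in $(0,1)$ of
\begin{equation}\label{rho}
\begin{split}
\ga(1-\rho_L)-\gam\rho_L-(1-q)\rho_L(1-\rho_L)&=0,\\
\gb\rho_R-\gd(1-\rho_R)-(1-q)\rho_R(1-\rho_R)&=0.
\end{split}
\end{equation}
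At $\rho_0:=(\ga+\gd)/(\ga+\gb+\gam+\gd)$ both left-hand sides equal $\Delta/(\ga+\gb+\gam+\gd)^2$. Hence $\Delta$ has the sign of $\rho_L-\rho_R$, and $\Delta\Gamma_n>0$ means that the current runs from high density to low.

\begin{theorem}\label{T1}
Let $n\ge1$, $\ga,\gb>0$ and $\gam,\gd,q\ge0$.
\begin{enumerate}
\item[(i)] If $\Delta\Gamma_n\ge0$, then $\pi_n$ is repulsive, and the number of particles in any interval is log-concave.
\item[(ii)] If $\Delta\Gamma_n\le0$, then $\pi_n$ satisfies the lattice condition. Hence, by the FKG inequality, all its tilts are positively associated.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
Let $q\ge0$, and let $\eta_t$ be the ASEP on $\bbZ$ started with particles exactly at the sites $x\le0$. For every $t\ge0$, the restriction of $\eta_t$ to any finite set is repulsive. The number of particles in any finite interval, or to the right of any site, is log-concave.
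\end{theorem}

Theorem \ref{T2} allows the drift to have either direction. The two theorems replace the representation by independent Bernoulli variables that is used in \cite{HJ}, as the next results illustrate.

\begin{corollary}\label{Cconc}
In the setting of Theorem \ref{T1}(i) or Theorem \ref{T2}, let $f$ be a function of $m$ sites which changes by at most $1$ when one site is changed. Then
\[
\P(|f-\E f|\ge x)\le2e^{-x^2/(2m)},\qquad x\ge0.
\]
\end{corollary}

\begin{corollary}\label{Cloc}
Fix $0\le q<1$.
\begin{enumerate}
\item[(i)] Let $N_t$ be the number of particles to the right of $0$ in $\eta_{t/(1-q)}$, let $s_t:=2^{-4/3}t^{1/3}$, and let $f_2$ be the GUE Tracy--Widom density. As $t\to\infty$, uniformly in $k\in\bbZ$,
\[
\P(N_t=k)=\frac1{s_t}\Bigl(f_2\Bigl(\frac{t/4-k}{s_t}\Bigr)+o(1)\Bigr).
\]
\item[(ii)] Fix rates with $\ga-\gam>(1-q)/2$ and $\gb-\gd>(1-q)/2$ (the maximal current phase). As $n\to\infty$, uniformly in $k\in\bbZ$,
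\[
\pi_n(\tau_1+\dots+\tau_n=k)=\frac2{\sqrt{\pi n}}\Bigl(e^{-4(k-n/2)^2/n}+o(1)\Bigr).
\]
\end{enumerate}
\end{corollary}

\begin{remark}
``Repulsive'' cannot be improved to ``strongly Rayleigh''. Otherwise $N_t$ would be a sum of independent Bernoulli variables and could not have a Tracy--Widom limit. The non-Gaussian limits in \cite{DEL} give the same conclusion for Theorem \ref{T1}(i).
\end{remark}

\begin{remark}
Both kinds of association pass to sums over disjoint intervals and to weak limits. They therefore hold for the increments of any scaling limit of the corresponding height functions, also when the rates depend on $n$.
\end{remark}

For the negative dependence we realize the configuration as the boundary gradient of a random height function on a planar graph. Multi-line descriptions of the ASEP are known: see \cite{ED,BL,Bryc} for the steady state and \cite{BBW,BP} for the step configuration. The usual Hall--Littlewood ensemble is not monotone \cite{CD}. Our observation is that a suitable spin parameter, together with some hidden vertices, gives a planar model with convex potentials. In case (ii) of Theorem \ref{T1} the series defining this model diverges, and we argue instead with the zeros of a family of polynomials.

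Section \ref{Sex} gives examples. Sections \ref{Splane} and \ref{Spol} treat the height functions and the polynomials. Theorem \ref{T1} is proved in Section \ref{Spf}, and Theorem \ref{T2} and the corollaries in Section \ref{Sstep}.

\section{Special cases}\label{Sex}

\begin{example}
$q=1$. Here $\Delta\Gamma_n=(\ga\gb-\gam\gd)^2(\ga+\gb+\gam+\gd)\ge0$. Only case (i) occurs, in agreement with \cite{HJ,BLV}.
\end{example}

\begin{example}
$\gam=\gd=0$. These are the $\ga/\gb$-staircase tableaux of \cite{HJ}, now with their $q$-weights. We have $\Delta=\ga\gb(\ga+\gb+q-1)$. Thus the diagonal is repulsive if $\ga+\gb+q\ge1$, and satisfies the lattice condition if $\ga+\gb+q\le1$.
\end{example}

\begin{example}
$\ga=\gb=1$, $\gam=\gd=0$. By \cite{Corteel}, $\pi_n$ describes the weak excedances of a random permutation of $n+1$ elements with weight $q^{\text{crossings}}$. The set of weak excedances is therefore negatively associated for every $q\ge0$.
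\end{example}

\begin{example}\label{ELig}
$\ga=\rho_L$, $\gam=q(1-\rho_L)$, $\gb=1-\rho_R$, $\gd=q\rho_R$ (Liggett's condition). Suppose that $0<\rho_L<\rho_R<1$. The dependence is negative when
\[
q^{n+1}\ge\frac{\rho_L(1-\rho_R)}{\rho_R(1-\rho_L)},
\]
and positive when the reverse inequality holds. The sign thus changes at an asymmetry of order $1/n$, where the process is reversible.
\end{example}

\section{Heights on planar graphs}\label{Splane}

We use the four functions theorem \cite{AD}: if $f_1,\dots,f_4\ge0$ on $\bbZ^m$ satisfy $f_1(x)f_2(y)\le f_3(x\wedge y)f_4(x\vee y)$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. It has two standard consequences. First, \eqref{lattice} is preserved when coordinates are summed out. Second (Holley's inequality), suppose that $w$ satisfies \eqref{lattice} and that $\varphi\le\varphi'$ are two assignments to a set of coordinates, each of finite positive total weight. Then the conditional law given $\varphi$ is stochastically smaller than the one given $\varphi'$.

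\begin{definition}\label{Dplanar}
Let $n\ge2$, and take a finite simple plane graph with vertex set $V$ whose outer face is bounded by a cycle $v_0v_1\cdots v_n$. Attach \emph{factors} to some edges and some inner triangular faces. A factor is a non-negative function of the integer heights at the vertices of its edge or face, which satisfies \eqref{lattice} and is unchanged when a constant is added to the heights. For $h\in\bbZ^V$, let $w(h)$ be the product of the factors.

Suppose that $w$ can be normalized to a probability measure on $\{h:h(v_0)=0\}$, under which $\tau_i:=h(v_i)-h(v_{i-1})\in\{0,1\}$ for $1\le i\le n$. Then the law of $\tau$ is called \emph{planar}.
\end{definition}

Any log-concave function of $h(v)-h(v')$ whose support is an interval is an edge factor. In particular, planar laws remain planar after tilting, or after conditioning on some of the $\tau_i$.

\begin{theorem}\label{Tplane}
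A planar law is repulsive, and under it $\tau_i+\dots+\tau_j$ is log-concave for all $i\le j$.
\end{theorem}

The log-concavity is known for convex pair potentials \cite{Sheffield}. The coupling below is in the spirit of disagreement percolation \cite{BM}, and the last step is the argument of Feder and Mihail \cite{FM}.

\begin{proof}
\emph{Log-concavity.} Let $v,v'\in V$ and $k<l$. Suppose that $h$ has the values $(1,k+1)$ at $(v,v')$ and $h'$ has the values $(0,l)$. Then $h\wedge h'$ and $h\vee h'$ have the values $(0,k+1)$ and $(1,l)$. The four functions theorem and translation invariance show that $h(v')-h(v)$ is log-concave.

\emph{A coupling.} Add edges without factors until all inner faces are triangles. Orient the outer cycle and consider the increments of $h$ along its $n+1$ edges. Let $e=vv'$ be one of these edges, and let $k$ and $k+1$ be possible values of its increment. We construct $h$ and $h'$, distributed according to $w$ given
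\[
h(v)=h'(v)=0,\qquad h(v')=k,\qquad h'(v')=k+1,
\]
such that the other boundary increments of $h$ and $h'$ agree, except for one that is smaller by $1$ for $h'$.

We sample the vertices one at a time, keeping $h\le h'\le h+1$ on the sampled set. At a new vertex $x$, we draw $h(x)$ from its conditional law given the sampled values of $h$, and $h'(x)$ from its conditional law given those of $h'$, using the same quantile. Holley's inequality for the pairs $(h,h')$ and $(h',h+1)$ gives $h(x)\le h'(x)\le h(x)+1$. The marginal laws are correct even if $x$ is chosen in the light of earlier values. We call $h'(x)-h(x)\in\{0,1\}$ the \emph{colour} of $x$.

The edge $e$ has both colours. Cross it into the adjacent triangle, and sample the third vertex unless this has already been done. The triangle has exactly one other two-coloured edge; cross that, and continue. No triangle has more than two such edges, so the path never returns to a triangle, and it ends at another boundary edge $e'$.

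The path cuts the disc in two, with colour $0$ always on one side and colour $1$ on the other. Let $V=V_0\cup V_1$ be the corresponding partition. All vertices of the crossed triangles have been sampled. Every other triangle lies within one $V_c$, and the sampled vertices in $V_c$ have colour $c$. By translation invariance, the conditional law of the rest of $h'$ is therefore that of the rest of $h$, shifted by $c$ on $V_c$. We may thus finish with $h'=h+\mathbf 1_{V_1}$, which changes the boundary increments only at $e$ and $e'$.

Taking $e=v_{i-1}v_i$, for the law conditioned on any other coordinates, we obtain the stochastic covering property. In particular,
\begin{equation}\label{one}
\Cov(g,\tau_i)\le0\qquad\text{if $g$ is increasing and does not depend on $\tau_i$.}
\end{equation}
Taking $e=v_nv_0$, we see that the law of $\tau$ given $\sum_i\tau_i=s$ increases stochastically with $s$. (The possible values of $s$ form an interval, by log-concavity.) Hence
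\begin{equation}\label{sum}
\sum_i\Cov(f,\tau_i)\ge0\qquad\text{if $f$ is increasing.}
\end{equation}

\emph{Negative association.} We use induction on the number of coordinates that are not almost surely constant. Let $f$ and $g$ be increasing functions of the coordinates in $I$ and outside $I$, respectively. We may assume that $f$ is not almost surely constant. By \eqref{sum}, and \eqref{one} for $f$, there is $i\in I$ with $\tau_i$ non-constant and $\Cov(f,\tau_i)\ge0$. Now
\[
\Cov(f,g)=\E\Cov(f,g\mid\tau_i)+\Cov\bigl(\E(f\mid\tau_i),\E(g\mid\tau_i)\bigr).
\]
The first term is at most $0$ by induction. So is the second, since $\E(f\mid\tau_i)$ is increasing and, by \eqref{one}, $\E(g\mid\tau_i)$ is decreasing. Tilts are planar too, so the law is repulsive.
\end{proof}

Both our applications involve lattice paths lying above one another. Consider one step of two neighbouring paths. The upper goes from height $U$ to $U'=U+\tau$, and the lower from $L$ to $L'=L+\gs$, where $\tau,\gs\in\{0,1\}$. Give this step the weight
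\begin{equation}\label{step}
\frac{1-q^{g}\,d^{\tau}\,b^{1-\gs}}{1-q},\qquad g:=U-L.
\end{equation}
It vanishes for a step from $g=0$ to $g=-1$, so paths that start in order stay in order.

\begin{lemma}\label{Lgadget}
Let $0<q\ne1$, and let $b$ and $d$ lie strictly between $q$ and $1$. For $g\ge0$, the weight \eqref{step} is the sum, over the heights at two new vertices, of a product of edge factors. The new vertices and edges can be drawn without crossings inside the quadrangle $UU'L'L$.
\end{lemma}

\begin{proof}
Write $d=\lambda q+1-\lambda$ and $b=\kappa q+1-\kappa$ with $0<\lambda,\kappa<1$. Join a new vertex $\tilde U$ to $U$ and $U'$, join a new vertex $\tilde L$ to $L$ and $L'$, and join $\tilde U$ to $\tilde L$. Give these five edges the factors
\[
\lambda^{\tilde U-U},\quad(1-\lambda)^{U'-\tilde U},\quad
\kappa^{L-\tilde L},\quad(1-\kappa)^{\tilde L-L'+1},\quad
\frac{1-q^{\tilde U-\tilde L}}{1-q},
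\]
each taken to be $0$ when its exponent is negative. All five are log-concave. The first four make $\tilde U-U$ and $L-\tilde L$ independent Bernoulli variables with means $\lambda\tau$ and $\kappa(1-\gs)$. The expectation of the fifth is then \eqref{step}.
\end{proof}

\section{The polynomials $H_\gth$}\label{Spol}

In this section $0<q<1$ and $(z)_k:=\prod_{i=0}^{k-1}(1-zq^i)$. For $\gth>0$ and a multiset $Y=\{y_1,\dots,y_m\}$ of real numbers, define
\begin{equation}\label{H}
H_\gth(Y;z):=\sum_{k=0}^m(-1)^ke_k(q^{y_1},\dots,q^{y_m})\,(z)_k\,(zq^{\gth+k})_{m-k},
\end{equation}
where $e_k$ is the elementary symmetric polynomial. We often omit $z$. Unions and differences of multisets respect multiplicities. By the $q$-binomial theorem, for $|z|<1$,
\begin{equation}\label{series}
\sum_{g=0}^\infty z^g\frac{(q^\gth)_g}{(q)_g}\prod_{y\in Y}(1-q^{g+y})
=\frac{(zq^{\gth+m})_\infty}{(z)_\infty}\,H_\gth(Y;z).
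\end{equation}
Inserting one more factor in \eqref{series} gives
\begin{align}
H_\gth(Y\cup\{y\};z)&=(1-zq^{\gth+m})H_\gth(Y;z)-q^y(1-z)H_\gth(Y;qz),\label{rec}\\
H_\gth(Y\cup\{\gth\})&=(1-q^\gth)H_{\gth+1}(Y),\label{top}\\
H_\gth(Y\cup\{0\})&=z(1-q^\gth)H_{\gth+1}(Y+1).\label{bot}
\end{align}
Replacing $k$ by $m-k$ in \eqref{H} and reversing the two products gives the symmetry
\begin{equation}\label{symm}
H_\gth(Y;z)=z^mq^{\binom m2+\sum_iy_i}\,H_\gth\bigl(\gth-Y;\,q^{1-m-\gth}/z\bigr).
\end{equation}

\begin{remark}
The recursion \eqref{rec} sends $z^k$ to $(1-q^{y+k})z^k+(q^{y+k}-q^{\gth+m})z^{k+1}$. Let all $y_i=a$, divide by $1-q$ and let $q\to1$. We obtain the recursion for the generalized Eulerian polynomials $P_{m,a,\gth-a}$ of \cite{HJ}, which describe Friedman's urn. For integer arguments, $H_\gth$ is closely related to the $q$-hit polynomials of Garsia and Remmel \cite{GR}.
\end{remark}

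\begin{definition}
A multiset $Y$ is \emph{$\gth$-admissible} if, for every integer $k\ge0$, it contains $-k$ whenever it has an element less than $-k$, and it contains $\gth+k$ whenever it has an element greater than $\gth+k$.
\end{definition}

A union of $\gth$-admissible multisets is $\gth$-admissible. If $Y$ is $\gth$-admissible, then both $Y$ and $Y+1$ are $(\gth+1)$-admissible.

The proof of the next lemma adapts the classical interlacing argument, used for $P_{m,a,b}$ in \cite{HJ}, to zeros that are separated by the ratio $q$; cf.\ \cite{Lamprecht}.

\begin{lemma}\label{Lroots}
If $Y$ is $\gth$-admissible, then $H(z):=H_\gth(Y;z)$ is not identically $0$, has non-negative coefficients, and satisfies
\begin{equation}\label{turan}
qH(z)H(q^2z)\le H(qz)^2,\qquad z>0.
\end{equation}
\end{lemma}

\begin{proof}
If $Y$ contains $\gth$ or $0$, then \eqref{top} or \eqref{bot} reduces the claim to a smaller $(\gth+1)$-admissible multiset. We may therefore assume $Y\subset(0,\gth)$. We show by induction on $m=|Y|$ that $H(z)=c\prod_{i=1}^m(z+\xi_i)$ with $c>0$ and
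\[
0<\xi_1<\xi_1/q<\xi_2<\xi_2/q<\dots<\xi_m.
\]
Let $\tilde H$ be obtained from $H$ by \eqref{rec}, with $0<y<\gth$. Then $\tilde H(0)>0$, and the coefficient of $z^{m+1}$ is $cq^m(q^y-q^\gth)>0$. At each of $-\xi_i$ and $-\xi_i/q$, one term in \eqref{rec} vanishes and the other has the sign $(-1)^i$. Thus $\tilde H$ has a zero in each of the $m+1$ components of $(-\infty,0)\setminus\bigcup_i[-\xi_i/q,-\xi_i]$, which completes the induction.

The function $\varphi(\xi):=(\xi+z)/(\xi+qz)$ decreases from $1/q$ to $1$ on $(0,\infty)$. Since the intervals $[\xi_i,\xi_i/q]$ are disjoint,
\[
\frac{H(z)H(q^2z)}{H(qz)^2}=\prod_{i=1}^m\frac{\varphi(\xi_i)}{\varphi(\xi_i/q)}\le\frac1q.\qedhere
\]
\end{proof}

For multisets of equal size, we write $Y\le Y'$ if their elements can be matched so that $y_i\le y_i'$ for all $i$.

\begin{lemma}\label{Lchain}
Let $Y\le Y'$ be $\gth$-admissible. One can pass from $Y$ to $Y'$ through $\gth$-admissible multisets by increasing one element at a time. At each step, the elements that stay fixed form a $\gth$-admissible multiset.
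\end{lemma}

\begin{proof}
Suppose that $Y\ne Y'$. Cancelling common elements preserves the order, so $y:=\min(Y\setminus Y')$ is less than $y':=\min(Y'\setminus Y)$. Replacing $y$ by $y'$ gives a multiset $Y''$ with $Y\le Y''\le Y'$. We check that it is admissible.

Suppose that $Y''$ has an element $x<-k$ but does not contain $-k$. Since $Y\le Y''$, we have $-k\in Y$. Hence $y=-k$ and $-k\notin Y'$. Then $Y'$ has no element less than $-k$, so $x\in Y\setminus Y'$, contrary to the choice of $y$.

Suppose that $Y''$ has an element $x>\gth+k$ but does not contain $\gth+k$. Since $Y''\le Y'$, we have $\gth+k\in Y'$, and hence $\gth+k\notin Y$. Then $Y$ has no element greater than $\gth+k$, so $x=y'$, contrary to the choice of $y'$.

Iteration gives the chain. Finally, if the fixed elements in a step lacked a point required for admissibility, then both $y$ and $y'$ would have to equal that point.
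\end{proof}

\begin{theorem}\label{TH}
Let $Y\le Y'$ and $Z\le Z'$ be $\gth$-admissible, let $m:=|Y|+|Z|$, and suppose that $zq^{\gth+m-1}<1<z$. Then
\begin{equation}\label{sub}
H_\gth(Y\cup Z)\,H_\gth(Y'\cup Z')\le H_\gth(Y\cup Z')\,H_\gth(Y'\cup Z).
\end{equation}
\end{theorem}

\begin{proof}
Join $Y$ to $Y'$ and $Z$ to $Z'$ by the chains of Lemma \ref{Lchain}. All values of $H_\gth$ on the resulting grid are positive by Lemma \ref{Lroots}, so it suffices to prove \eqref{sub} for one square of the grid. There the fixed elements form an admissible multiset $X$ of size $m-2$. Put $H(z):=H_\gth(X;z)$ and $r:=zq^{\gth+m-1}$. Two applications of \eqref{rec} give
\[
H_\gth(X\cup\{x,y\})=c_0-c_1(q^x+q^y)+c_2q^{x+y},
\]
where
\begin{gather*}
c_0=(1-r/q)(1-r)H(z),\qquad c_1=(1-z)(1-r)H(qz),\\
c_2=(1-z)(1-qz)H(q^2z).
\end{gather*}
The left-hand side of \eqref{sub} minus the right-hand side is thus a positive multiple of $c_0c_2-c_1^2$. After division by $(z-1)(1-r)>0$, we have to show that
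\begin{equation}\label{need}
(qz-1)(1-r/q)H(z)H(q^2z)\le(z-1)(1-r)H(qz)^2.
\end{equation}
This is trivial unless $qz-1$ and $1-r/q$ have the same sign. If both are positive, it follows from \eqref{turan}, because $qz-1<q(z-1)$ and $1-r/q<1-r$. If both are negative, then $q^{\gth+m-1}=r/z>q^2$, so $m=2$ and $H=1$. In that case $r<qz$, whence $1-qz<1-r$ and $r/q-1<z-1$, and \eqref{need} follows again.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{Spf}

We may assume $n\ge2$. If $\Delta=0$, then $\pi_n$ is the Bernoulli product measure with density $\rho_0$. If $\Gamma_n=0$, the product measure with odds $q^{1-i}\ga/\gam$ at site $i$ satisfies detailed balance. Product measures have all the asserted properties, so let $\Delta\Gamma_n\ne0$.

The law $\pi_n$ is continuous in the rates, and the conclusions are preserved by limits. Hence we may assume that all rates are positive and $q\ne1$. Reflecting the interval and rescaling time replaces $(\ga,\gb,\gam,\gd,q)$ by $(\gd,\gam,\gb,\ga,1)/q$, and changes the signs of both $\Delta$ and $\Gamma_n$. We therefore assume $0<q<1$.

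Put $A:=(1-\rho_L)/\rho_L$, $C:=\rho_R/(1-\rho_R)$, $b:=\gam/(\ga A)$ and $d:=\gd/(\gb C)$. Then \eqref{rho} becomes
\[
\ga(1+A)(1-b)=1-q=\gb(1+C)(1-d),
\]
so the positive boundary rates are parametrized by $A,C>0$ and $b,d\in(0,1)$. Write
\[
b=q^{\gth_b},\qquad d=q^{\gth_d},\qquad\gth:=\gth_b+\gth_d,\qquad z:=AC,\qquad r:=zq^{\gth+n-1}.
\]
Then $\Delta$ has the sign of $1-z$, and $\Gamma_n$ has the sign of $1-r$. Since $r<z$, part (i) concerns the two cases $z<1$ and $r>1$, and part (ii) the case $r<1<z$.

For $\tau,\gs\in\{0,1\}^n$, let
\[
S_j:=\sum_{i\le j}(\tau_i-\gs_i),\qquad a_j:=\gth_d\tau_j+\gth_b(1-\gs_j),
\]
and
\begin{equation}\label{F}
F(\tau,\gs):=C^{S_n}H_\gth\bigl(\{S_{j-1}+a_j:1\le j\le n\};z\bigr).
\end{equation}
The multiset in \eqref{F} is $\gth$-admissible. Indeed, $0\le a_j\le\gth$, so an element less than $-k$ can occur only after $S$ has stepped from $-k$ to $-k-1$, and that step contributes the element $-k$. Similarly, a step from $k$ to $k+1$ contributes $\gth+k$. Hence $F>0$ by Lemma \ref{Lroots}.

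For $z<1$ the next lemma is a form of the representation of Enaud and Derrida \cite{ED}. In the case $b=d=q$ of Example \ref{ELig}, a positive formula of this kind for all $z$ is due to Bryc \cite{Bryc}; see also \cite{SY}.

\begin{lemma}\label{Ltwo}
For all $A,C>0$ and $b,d\in(0,1)$, $\pi_n(\tau)$ is proportional to $\sum_\gs F(\tau,\gs)$.
\end{lemma}

\begin{proof}
Define matrices and vectors indexed by $g\ge0$ by
\begin{gather*}
D_{g,g}=1-dq^g,\qquad D_{g,g+1}=1-bdq^g,\\
E_{g,g}=1-bq^g,\qquad E_{g,g-1}=1-q^g,\\
W_g=A^g(bd)_g/(q)_g,\qquad V_g=C^g,
\end{gather*}
all other matrix entries being $0$. Direct multiplication gives
\begin{equation}\label{ansatz}
\begin{gathered}
DE-qED=(1-q)(D+E),\\
W(E-bAD)=(1-b)(1+A)W,\\
(D-dCE)V=(1-d)(1+C)V.
\end{gathered}
\end{equation}
The last two relations say that $W(\ga E-\gam D)=(1-q)W$ and $(\gb D-\gd E)V=(1-q)V$. For $z<1$ all the sums involved converge absolutely. By the matrix ansatz \cite{DEHP}, the numbers $W\prod_j(\tau_jD+(1-\tau_j)E)V$ then solve the balance equations. With $g_j:=g_0+S_j$, they equal
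\begin{equation}\label{paths}
\sum_\gs\sum_{g_0\ge0}W_{g_0}C^{g_n}\prod_{j=1}^n\bigl(1-q^{g_{j-1}}d^{\tau_j}b^{1-\gs_j}\bigr),
\end{equation}
since terms with some $g_j<0$ vanish. By \eqref{series}, the inner sum is a constant times $F(\tau,\gs)$. The balance equations for $\sum_\gs F$ are rational identities in $A$, so they hold for all $A>0$.
\end{proof}

The following lemma plays a role similar to that of the theorem on subtableaux in \cite{HJ}. We keep $A$ and $C$ fixed and display $b$ and $d$.

\begin{lemma}\label{Lshift}
As functions of $\tau\in\{0,1\}^n$,
\begin{align*}
\pi_n^{qb,d}(\tau)&\propto\pi_{n+1}^{b,d}(0\tau)+b\,\pi_{n+1}^{b,d}(1\tau),\\
\pi_n^{b,qd}(\tau)&\propto\pi_{n+1}^{b,d}(\tau1)+d\,\pi_{n+1}^{b,d}(\tau0).
\end{align*}
\end{lemma}

\begin{proof}
The first relation in \eqref{ansatz} implies
\begin{multline*}
(E+bD)\bigl(E-qbAD-(1-qb)(1+A)\bigr)\\
=\bigl(E-bAD-(1-b)(1+A)\bigr)(E+qbD).
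\end{multline*}
Hence the positive vector $W(E+bD)$ satisfies the second relation in \eqref{ansatz} with $qb$ in place of $b$. The matrix ansatz gives the first claim for $z<1$, and it extends to all $z$ by rationality. The second claim follows by reflecting the interval and exchanging particles and holes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
The two sides in Lemma \ref{Lshift} have the same $z$ and the same $r$. By continuity we may assume that $\gth_b$ and $\gth_d$ are not integers. Iterating the lemma then exhibits $\pi_n$ as the restriction to an interval of a tilt of a longer system with $b,d\in(q,1)$. It thus suffices to show that, for such $b$ and $d$, either $\tau$ or $1-\tau$ has a planar law.

Suppose first that $z<1$. We show, more generally, that $\tau$ has a planar law under every tilt of $F$, with fields on both $\tau$ and $\gs$. Take an upper path $U_0,\dots,U_n$ with increments $\tau_j$, and a lower path $L_1,\dots,L_n$ with increments $\gs_j$, so that $g_j=U_j-L_j$. Close the outer cycle by an edge $U_nU_0$ drawn below everything else. In \eqref{paths}, the steps $j\ge2$ are covered by Lemma \ref{Lgadget}. The term $C^{g_n}$, the restrictions of the increments to $\{0,1\}$, and the fields other than that on $\gs_1$ are edge factors.

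It remains to treat $W_{g_0}$ and the first step. Let $t$ be the field on $\gs_1$. Summing over $\gs_1$ with $g_1=g$ fixed gives a weight $f_{\tau_1}(g)$ on the triangle $U_0U_1L_1$. It vanishes for $g<0$, and for $g\ge0$
\[
f_0(g)=(1+tA)W_g(1-bcq^g),\qquad f_1(g)=\frac{1+tA}A\,W_g(1-cq^g),
\]
where $c:=(1+tAd)/(1+tA)\in(d,1)$. The allowed pairs $(U_0,U_1)$ form a chain $\dots<(x,x)<(x,x+1)<(x+1,x+1)<\cdots$. The lattice condition therefore holds if the ratios of the weights of consecutive pairs increase with $L_1$, that is, with $K:=q^g$. These ratios are
\[
\frac{f_1(g+1)}{f_0(g)}=\frac{1-bdK}{1-bcK}\cdot\frac{1-cqK}{1-qK},
\qquad
\frac{f_0(g)}{f_1(g)}=A\,\frac{1-bcK}{1-cK},
\]
and all three fractions increase with $K$. The total weight is finite since $z<1$. Hence the law is planar.

Suppose next that $r>1$. Replacing $(\tau,\gs)$ by $(1-\tau,1-\gs)$ replaces the multiset $Y$ in \eqref{F} by $\gth-Y$. Moreover, $S_n$ and $\sum_{y\in Y}y$ are affine functions of $(\tau,\gs)$. By \eqref{symm}, the law of $(1-\tau,1-\gs)$ is therefore a tilt of the weight \eqref{F} with $z$ replaced by $1/r<1$. By the first case, $1-\tau$ has a planar law.

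In both cases Theorem \ref{Tplane} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Here $r<1<z$. We show that $F$ satisfies the lattice condition in the $2n$ variables $\tau_j$ and $1-\gs_j$; summing over $\gs$ then gives the result. Since $F>0$, it suffices to vary two variables at a time.

We first move the origin in \eqref{F}. Let $a_j':=\gth_b(1-\tau_j)+\gth_d\gs_j$ and
\[
Y_k:=\{S_j-S_k+a_j':1\le j\le k\},\qquad Z_k:=\{S_{j-1}-S_k+a_j:k<j\le n\}.
\]
We claim that
\begin{equation}\label{root}
F(\tau,\gs)=A^{-S_k}C^{S_n-S_k}H_\gth(Y_k\cup Z_k),\qquad0\le k\le n.
\end{equation}
For $k=0$ this is \eqref{F}. If $\tau_k=\gs_k$, then $a_k=a_k'$, and nothing changes between $k-1$ and $k$. Otherwise $(a_k,a_k')$ is $(0,\gth)$ for a step down and $(\gth,0)$ for a step up, and we use
\[
H_\gth(X\cup\{0\})=zH_\gth\bigl((X+1)\cup\{\gth\}\bigr),
\]
which follows from \eqref{top} and \eqref{bot}. This proves \eqref{root}. Both $Y_k$ and $Z_k$ are $\gth$-admissible, by the argument after \eqref{F} applied to the walk $S-S_k$ read backwards and forwards from $k$. The prefactor in \eqref{root} is a product of fields and can be ignored.

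Suppose that the two variables belong to sites $i<j$, and take $k=i$. Raising the first variable decreases $Y_i$ and does not affect $Z_i$. Raising the second increases $Z_i$ and does not affect $Y_i$. The required inequality is then \eqref{sub}.

Suppose that the variables are $\tau_i$ and $1-\gs_i$, and take $k=i-1$. With $Y:=Y_{i-1}$ and $Z:=Z_i$, which do not depend on these variables, put
\[
G(a,s):=H_\gth\bigl(Y\cup\{a\}\cup(Z+s)\bigr).
\]
We need $G(0,-1)G(\gth,1)\ge G(\gth_b,0)G(\gth_d,0)$. By \eqref{rec} and Lemma \ref{Lroots}, $G(a,0)=c+c'q^a$ with $c,c'>0$, because $r<1<z$. Hence
\[
G(0,0)G(\gth,0)-G(\gth_b,0)G(\gth_d,0)=cc'(1-b)(1-d)>0.
\]
Furthermore, by \eqref{top} and \eqref{bot},
\[
\frac{G(0,-1)\,G(\gth,1)}{G(0,0)\,G(\gth,0)}
=\frac{H_{\gth+1}((Y+1)\cup Z)\,H_{\gth+1}(Y\cup(Z+1))}
{H_{\gth+1}((Y+1)\cup(Z+1))\,H_{\gth+1}(Y\cup Z)}.
\]
This is at least $1$ by Theorem \ref{TH}, applied with $\gth+1$ and $m=n-1$.
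\end{proof}

\section{The step configuration}\label{Sstep}

We approximate $\eta_t$ by a stochastic six-vertex model and show that the law of the latter is a limit of planar laws. By continuity we may assume $0<q\ne1$ and $t>0$.

Let $M$ be large and $p:=t/M$. A \emph{gate} acts on two neighbouring sites: it changes $10$ to $01$ with probability $p$, changes $01$ to $10$ with probability $qp$, and otherwise does nothing. Let $R$ be its $4\times4$ transition matrix. Put
\[
u:=1,\qquad v:=\frac{1-p}{1-qp},\qquad s:=\sqrt q.
\]
On the sites $-M+1,\dots,M$, start from the configuration $1^M0^M$. Give the first $M$ sites the label $u$ and the others the label $v$. In each round, apply a gate to every neighbouring pair labelled $(u,v)$, and exchange the two labels. After $2M-1$ rounds all the $v$'s precede all the $u$'s. Let $\mathcal R$ be the transition matrix of this whole procedure, and $\mu_M$ the law of the final configuration.

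\begin{lemma}\label{Llimit}
Extend configurations by $1$'s to the left and $0$'s to the right. As $M\to\infty$, $\mu_M$ converges in total variation to the law of $\eta_t$.
\end{lemma}

\begin{proof}
The bond $(x,x+1)$ is used in every second round from round $|x|+1$ to round $2M-1-|x|$. Realize each gate by an attempted right jump with probability $p$ or an attempted left jump with probability $qp$, and let a round last for time $t/(2M)$. On any finite set of bonds, the attempts converge to independent Poisson processes of rates $1$ and $q$ on $[0,t]$. The interval of sites that have ever changed grows only through attempts at its two ends, so its length is tight. The result follows.
\end{proof}

For a label $x$, an integer $g$ and $\gs,\tau\in\{0,1\}$, let
\[
w_x(g;\gs,\tau):=x^\tau\,\frac{1-q^g(s/x)^\tau(sx)^{1-\gs}}{1-q}.
\]
Apart from the field $x^\tau$, this is \eqref{step} with $b=sx$ and $d=s/x$. For large $M$ both labels are close to $1$, so $b$ and $d$ lie strictly between $q$ and $1$. This is the reason for choosing $s=\sqrt q$. For fixed $g$, define the $4\times4$ matrix
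\[
B_{x,y}(\gs_1\gs_2,\tau_1\tau_2):=w_x(g;\gs_1,\tau_1)\,w_y(g+\tau_1-\gs_1;\gs_2,\tau_2).
\]
Then
\begin{equation}\label{YB}
B_{u,v}R=RB_{v,u}.
\end{equation}
This is the Yang--Baxter equation for the higher spin six-vertex weights \cite{Borodin,BP}. Each entry can be checked directly from $(1-p)u=(1-qp)v$. For example, with $K=q^g$, the entry $(10,10)$ of $(1-q)^2(B_{u,v}R-RB_{v,u})$ is
\begin{multline*}
(1-p)\bigl[(u-sK)(1-svK)-(v-sK)(1-suK)\bigr]\\
+pv\bigl[(1-K)(q-s^2K)-(1-s^2K)(1-qK)\bigr]\\
=\bigl((1-p)(u-v)-pv(1-q)\bigr)(1-s^2K^2)=0.
\end{multline*}

\begin{lemma}\label{Lstep}
For large $M$, $\mu_M$ is a limit of planar laws.
\end{lemma}

\begin{proof}
Number the sites $1,\dots,2M$. Given labels $x_1,\dots,x_{2M}$, consider the matrix indexed by configurations with $M$ particles whose $(\gs,\tau)$ entry is
\[
\prod_{j=1}^{2M}w_{x_j}(g_{j-1};\gs_j,\tau_j),\qquad g_j:=\sum_{i\le j}(\tau_i-\gs_i).
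\]
Call it $T$ for the initial order of the labels and $T'$ for the final order. The entries are non-negative and vanish unless all $g_j\ge0$, so both matrices are triangular for the dominance order. Using \eqref{YB} once for each gate, we obtain
\begin{equation}\label{inter}
T\mathcal R=\mathcal RT'.
\end{equation}
The row of $T$ indexed by $1^M0^M$ has only one non-zero entry, the diagonal entry
\[
\lambda:=w_u(0;1,1)^M\,w_v(0;0,0)^M.
\]
Hence \eqref{inter} gives $\mu_MT'=\lambda\mu_M$.

The diagonal entry of $T'$ at $\gs$ is a positive constant times $\prod_j\psi(x_j)^{\gs_j}$, where $\psi(x):=(x-s)/(1-sx)$ is positive near $1$. There $\psi'$ has the sign of $1-q$, and so has $u-v$. Thus $\psi(v)<\psi(u)$. The largest diagonal entry is therefore attained only at $\gs^*:=0^M1^M$, and it equals $\lambda$. So $\lambda$ is a simple eigenvalue of $T'$, and all other eigenvalues are smaller in modulus. The row $\gs^*$ of $(T'/\lambda)^k$ consequently converges as $k\to\infty$ to a multiple of $\mu_M$. The multiple is not $0$, since the entry at $\gs^*$ is always $1$.

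It remains to see that this row is proportional to a planar law. It is the weight of the top path in a system of $k+1$ paths with common endpoints. The bottom path is fixed to have the increments $\gs^*$, and neighbouring paths interact through the weights $w_{x_j}$. Draw the paths as disjoint arcs between their two endpoints, apply Lemma \ref{Lgadget} to every step of every neighbouring pair, and join the endpoints by an edge below the bottom path. This is a model as in Definition \ref{Dplanar}, whose boundary increments are those of the top path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{Lstep} and Theorem \ref{Tplane}, $\mu_M$ is repulsive and gives a log-concave number of particles in every interval. By Lemma \ref{Llimit}, these properties pass to $\eta_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cconc}]
We argue as in \cite{PP}, revealing the $m$ sites one at a time. By the stochastic covering property, the two possible values of the next conditional expectation of $f$ differ by at most $2$. The Azuma--Hoeffding inequality gives the bound.
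\end{proof}

\begin{proof}[Proof of Corollary \ref{Cloc}]
Suppose that $X_m$ are log-concave, that $s_m\to\infty$, and that $(X_m-c_m)/s_m$ converges in distribution to a law with a continuous density $f$. Then $\max_k\P(X_m=k)\to0$. Interpolate $\log\P(X_m=k)$ linearly and rescale. For a unimodal function, the sum and the integral over any interval differ by at most a constant times the maximum. We thus obtain log-concave functions with integrals tending to $1$ that converge weakly to $f$. Log-concave densities that converge weakly to a continuous density converge uniformly \cite[Proposition 2]{CS}. Hence
\[
s_m\P(X_m=k)=f\bigl((k-c_m)/s_m\bigr)+o(1),\qquad\text{uniformly in }k.
\]

In (i), $(t/4-N_t)/s_t$ converges to the GUE Tracy--Widom law \cite{Joh,TW}, and $N_t$ is log-concave by Theorem \ref{T2}. In (ii), $(\sum_i\tau_i-n/2)/\sqrt n$ converges to $N(0,1/8)$ \cite{DEL,BW}. The assumptions give $\Gamma_n>0$. They also give $\rho_L>1/2>\rho_R$ when $\gam,\gd>0$, and hence $\Delta\ge0$ in all cases. So Theorem \ref{T1}(i) applies.
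\end{proof}

\begin{remark}
Start the ASEP on $\bbZ$ from the product measure with density $\rho_L$ on the sites $x\le0$ and $\rho_R$ on the others. At time $0$, the derivative of the covariance of the sites $0$ and $1$ is $-(\rho_L-\rho_R)$ times the current between them. In view of Theorem \ref{T1}, it is natural to ask whether the sign of this quantity decides between negative and positive association at all times. Theorem \ref{T2} gives the case $(\rho_L,\rho_R)=(1,0)$; we leave the general case open.
\end{remark}

\end{document}
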